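\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Stokes preconditioners on arbitrary domains]{Optimal preconditioners for the Stokes problem\\ on arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Stokes problem, clamped plate, inf-sup condition, capacity, unstructured grid, preconditioning}

\begin{abstract}
This paper reduces the Stokes problem, whose planar form is the biharmonic equation for the stream function, to scalar problems of Poisson type with constants that do not depend on the domain. For every bounded open set in $\R^d$, $d\ge2$, the inverse of the pressure Schur complement is proved to be spectrally equivalent to $I+(-\dv k\nabla)^{-1}$. The permeability $k$ is given by an explicit capacity integral, and the constants depend on $d$ alone. This determines the range of the divergence on $H^1_0$, and the inf-sup constant up to a dimensional factor, without any geometric hypothesis. The equivalence carries over to finite elements on all shape-regular grids. A bounded number of Poisson-type solves per digit of accuracy therefore suffices on any polyhedral domain, and a solver of nearly linear cost follows.
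\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We ask whether the clamped plate and Stokes problems can be reduced to a bounded number of Poisson problems when both the grid and the domain are arbitrary. Unstructured grids are used mainly because domains are complicated. Porous media and networks of channels have geometric detail at every scale down to the mesh size. For them, a constant that depends on the domain depends in effect on the number of unknowns.

Zhang and Xu \cite{ZX} reduced plate problems to Poisson problems on quasi-uniform unstructured grids of a fixed polygon, through a trace theory that rests on an auxiliary Stokes problem. Graded grids were treated later, see \cite{FZ,Morley3d}. Standard Stokes preconditioners replace the pressure Schur complement by the identity \cite{MW}. Their quality is governed by the inf-sup constant of the domain, which degenerates in long channels \cite{CO} and in perforated media \cite{Al}. A known remedy is to add the inverse of a Darcy operator. Cahouet and Chabard \cite{CC} introduced it for time-dependent flow, and it has been adapted to channel-dominated and slender domains \cite{MBF,SKKM}. These results concern special classes of geometries. It is not evident that a scalar Darcy operator can describe viscous flow among walls, fibres and particles of all sizes.

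We prove that it always can. With $\gamma(x,s)$ the relative capacity of the complement of $\Omega$ in the ball $B(x,s)$, put
\[
b(x)=\int_0^\infty\gamma(x,s)\,\frac{ds}{s^2}.
\]
Our main result, Theorem \ref{thm:main}, is that for every bounded open $\Omega\subset\R^d$ and every $p\in L^2(\Omega)$,
\[
\sup_{u\in H^1_0(\Omega)^d}\frac{(p,\dv u)^2}{\|\nabla u\|^2}\ \approx\ \inf_q\ \int_\Omega |p-q|^2+b^{-2}|\nabla q|^2,
\]
with constants that depend only on $d$. Thus $k=b^{-2}$ is a permeability valid for every geometry. Theorems \ref{thm:disc} and \ref{thm:cost} turn this into a uniform preconditioner and a solver of nearly linear cost. To our knowledge, this is the first reduction of the Stokes problem to scalar problems that is proved to be uniform over all domains.

The difficulty lies in obstacles of small capacity. A test velocity must vanish on them, but cutting it off changes its divergence by an amount as large as the quantity to be estimated. We overcome this with two estimates for gradients carried by such obstacles. One uses the pointwise positivity of the Stokeslet, and the other a monotonicity property of the heat flow.

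Section \ref{sec:model} states the problems, and Section \ref{sec:pre} collects tools from potential theory. The two estimates are proved in Section \ref{sec:grad} and the main theorem in Section \ref{sec:main}. Section \ref{sec:sol} presents the solvers. Section \ref{sec:con} contains remarks and bibliographic comments.

\section{Model problems and their discretization}\label{sec:model}

\subsection{Model problems}
Let $\Omega\subset\R^d$, $d\ge2$, be bounded and open. The Stokes problem is
\[
-\Delta u+\nabla p=f,\qquad \dv u=0\quad\text{in }\Omega,\qquad u\in H^1_0(\Omega)^d.
\]
On a simply connected polygon, $u=\operatorname{curl}\psi$ with $\psi\in H^2_0(\Omega)$, and the problem becomes that of the clamped plate. The quadratic form of the pressure Schur complement is $\cN(p)^2$, where
\[
\cN(p)=\sup_{0\ne u\in H^1_0(\Omega)^d}\frac{(p,\dv u)}{\|\nabla u\|}.
\]
By the Riesz theorem, every $p\in L^2(\Omega)$ satisfies
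\begin{equation}\label{eq:G}
\nabla p=\dv G\ \text{ in }\Omega\quad\text{for some }G\in L^2(\Omega)^{d\times d}\text{ with }\|G\|=\cN(p).
\end{equation}
The divergence of a matrix is taken by rows.

We write $\|\cdot\|_D$ for the norm of $L^2(D)$, and omit $D$ when it is $\Omega$ or $\R^d$. We put $B_r=B(0,r)$, and $aB$ is the concentric dilate of a ball $B$. The constants in $\lesssim$ and $\approx$, and those called $c$ or $C$, depend only on $d$ and, when a grid is present, on its shape regularity. Further dependence is shown by subscripts. \emph{No constant depends on $\Omega$.}

\subsection{Finite element problems}
In statements about grids, $\Omega$ is connected and is the interior of the union of a conforming shape-regular grid $\mathcal T_h$ of $N$ closed simplices. Quasi-uniformity is not assumed. A simplex $T$ has diameter $h_T$ and barycenter $x_T$.

Let $V_h$ be the Crouzeix--Raviart space of piecewise affine vector fields whose face means are continuous and vanish on $\partial\Omega$. Let $Q_h$ consist of the piecewise constants of mean zero. Define $A_h$ by $(A_hu,v)=(\nabla_hu,\nabla_hv)$, and let $D_h=-\dv_h:V_h\to Q_h$. The system operator and its Schur complement are
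\begin{equation}\label{eq:sys}
\mathcal A_h=\begin{pmatrix}A_h&D_h^*\\ D_h&0\end{pmatrix},\qquad S_h=D_hA_h^{-1}D_h^*,
\end{equation}
with adjoints taken in $L^2$.

\section{Preliminaries: capacities and potentials}\label{sec:pre}

\subsection{Capacity and the weight $b$}
For $s>0$ and compact $K$, let
\[
\cp_s(K)=\inf\{\|\nabla v\|^2+s^{-2}\|v\|^2:\ v\in C_c^\infty(\R^d),\ v\ge1\text{ on }K\},
\]
and let $\Gamma_s$ be the kernel of $(s^{-2}-\Delta)^{-1}$. We use the following classical facts \cite{AH,HKM}. Here ``q.e.'' means outside a set of capacity zero.
\begin{itemize}
\item $K$ carries an equilibrium measure $\mu$ of mass $\cp_s(K)$. Its potential $\Gamma_s*\mu$ is at most $1$. It equals $1$ q.e.\ on $K$, and everywhere on $K$ if $K$ is a finite union of closed balls.
\item This potential lies below every nonnegative supersolution of $s^{-2}-\Delta$ that is at least $1$ on $K$. Moreover $\mu(K')\le\cp_s(K')$ for compact $K'$.
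\item A quasicontinuous function in $H^1(\R^d)$ that vanishes q.e.\ outside $\Omega$ belongs to $H^1_0(\Omega)$. Bounded superharmonic functions are quasicontinuous and locally in $H^1$.
\end{itemize}
Define
\begin{equation}\label{eq:b}
\begin{gathered}
\gamma(x,s)=s^{2-d}\cp_s\big(\overline{B(x,s)}\setminus\Omega\big),\\
b(x)=\int_0^\infty\gamma(x,s)\frac{ds}{s^2},\qquad W(x,\ell)=\int_0^\ell\gamma(x,s)\frac{ds}s.
\end{gathered}
\end{equation}
Directly from the definition,
\begin{equation}\label{eq:mono}
\gamma\lesssim1,\qquad \gamma(x,s)\le(t/s)^d\gamma(y,t)\quad\text{if }B(x,s)\subset B(y,t).
\end{equation}
For $x\in\Omega$ we have $W(x,\infty)=\infty$ and $1/\diam\Omega\lesssim b(x)\lesssim1/\dist(x,\partial\Omega)$.

\begin{lemma}\label{lem:hardy}
It holds that $\|bu\|\lesssim\|\nabla u\|$ for all $u\in H^1_0(\Omega)$.
\end{lemma}
\begin{proof}
By density, take $u\in C_c^\infty(\Omega)$, and put $v=|u|$. Let $R_s=(1-s^2\Delta)^{-1}$ on $\R^d$, let $R_s^\Omega$ be its Dirichlet counterpart on $\Omega$, and put $H_s=R_sv-R_s^\Omega v\ge0$. Since
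\[
\int_0^\infty\Big(1-\frac1{1+s^2\lambda}\Big)\frac{ds}{s^2}=\frac\pi2\sqrt\lambda,
\]
the spectral theorem, applied to both Laplacians, gives $\|\int_0^\infty H_ss^{-2}ds\|_\Omega\le\pi\|\nabla v\|$.

Fix $x\in\Omega$. Let $v_s$ be the mean of $v$ on $B(x,s)$, and let $U$ be the $\cp_s$-equilibrium potential of $\overline{B(x,s)}\setminus\Omega$. We have $R_sv\ge cv_s$ on $\overline{B(x,s)}$, hence $R_sv\ge cv_sU$ everywhere. So $(cv_sU-H_s)_+$ is bounded by $R_s^\Omega v$ and lies in $H^1_0(\Omega)$. Both $U$ and $H_s$ are annihilated by $s^{-2}-\Delta$ in $\Omega$. The maximum principle yields
\[
H_s(x)\ge cv_sU(x)\gtrsim v_s\,\gamma(x,s).
\]
Also $|v(x)-v_s|\lesssim s\,\mathcal M|\nabla v|(x)$, where $\mathcal M$ is the maximal operator.

Choose $\ell$ with $W(x,\ell)=1$. The part of the integral $b(x)$ over $s<\ell$ is at least $1/\ell$, and the rest is $\lesssim1/\ell$. Therefore
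\[
b(x)v(x)\lesssim v(x)\int_0^\ell\gamma(x,s)\frac{ds}{s^2}\lesssim\int_0^\infty H_s(x)\frac{ds}{s^2}+\mathcal M|\nabla v|(x).
\]
Taking $L^2(\Omega)$ norms completes the proof.
\end{proof}

\subsection{The potential attached to a ball}
Let $g(x)=\int_{|x|}^{1000}s^{1-d}ds$, a positive multiple of a fundamental solution of $-\Delta$. For $|x|\le100$ we have $g\approx\Gamma_1$; fix $C_0$ with $C_0g\ge\Gamma_1$ there. We shall use the elementary bound
\begin{equation}\label{eq:conv}
\int_{B_{10}}|x-y|^{1-d}|x-y'|^{1-d}dx\lesssim g(y-y'),\qquad y,y'\in B_{10}.
\end{equation}

For $B=B_1$, let $\mu$ be the $\cp_1$-equilibrium measure of $\overline{B_{10}}\setminus\Omega$, and put $U_B=C_0\,g*\mu$. For any other ball $B$, define $U_B$ by translation and scaling. Then $U_B$ is superharmonic, $0\le U_B\lesssim1$ on $90B$, and $U_B\ge1$ q.e.\ on $10B\setminus\Omega$.

For $B=B_1$ and $U=U_B$ we have
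\begin{equation}\label{eq:cacc}
\|\psi\nabla U\|\lesssim\|\nabla\psi\|\quad\text{for }\psi\in H^1_0(B_{90}),\qquad \Gamma_1*\big(|\nabla U|^21_{B_8}\big)\lesssim1.
\end{equation}
Indeed, let $a=\sup U$. The first bound follows by testing $-\Delta U\ge0$ with $(a-U)\psi^2$. For the second, $aU-U^2/2$ is bounded and nonnegative on $B_{90}$, and $-\Delta(aU-U^2/2)\ge|\nabla U|^2$. So it dominates the Green potential of $|\nabla U|^2$ in $B_{90}$.

\begin{lemma}\label{lem:wiener}
There is $\delta_0=\delta_0(d)\in(0,1)$ such that, for every ball $B$ of radius $\ell$:
\begin{enumerate}
\item $U_B(y)\lesssim W(y,32\ell)$ for $y\in B$;
\item $W(y,\ell)\lesssim1$ if $y\in8B$ and $U_B(y)<\delta_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $B=B_1$. For $y\in B_8$ we have $U_B(y)\approx\int_0^{32}\mu(B(y,s))s^{1-d}ds$. Since $\mu(B(y,s))\lesssim s^{d-2}\gamma(y,s)$ for $s\le32$, the first item follows.

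For the second, let $s\le1$, $K=\overline{B(y,s)}\setminus\Omega$ and $x\in K$. If $x'\notin B(y,2s)$, then $g(x-x')\lesssim g(y-x')$. If $x'\in B(y,2s)$, splitting the integral that defines $g$ at $4s$ gives $g(x-x')\le C\Gamma_s(x-x')+g(y-x')$. Hence
\[
1\le U_B\le C\,\Gamma_s*\big(\mu|_{B(y,2s)}\big)+CU_B(y)\quad\text{q.e. on }K.
\]
Take $\delta_0\le1/(2C)$ and integrate against the $\cp_s$-equilibrium measure of $K$. This gives $\cp_s(K)\lesssim\mu(B(y,2s))$, so $W(y,1)\lesssim U_B(y)$.
\end{proof}

The next lemma expresses that the set where a potential is small is connected through the set where it is less than one.

\begin{lemma}\label{lem:trunc}
There is $\kappa=\kappa(d)\in(0,1/4)$ with the following property. Let $U\ge0$ be superharmonic in $B_4$, let $q$ be measurable on $B_1$ with a median $m$, and let $0\le f\in L^1(B_1)$. Suppose that for every Lipschitz $\Phi:\R\to[0,1]$, the function $w=(1-U)_+\Phi(q)$ lies in $W^{1,1}(B_1)$ and satisfies $|\nabla w|\le|\nabla U|+\Lip(\Phi)f$. Then
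\[
|q(y)-m|\lesssim \mathcal If(y):=\int_{B_1}\frac{f(x)\,dx}{|x-y|^{d-1}}\qquad\text{for a.e. }y\in B_1\text{ with }U(y)\le4\kappa.
\]
\end{lemma}
\begin{proof}
First, $\mathcal I|\nabla U|\lesssim U$ on $B_1$. To see this, write $U$ as the Green potential in $B_3$ of its Riesz measure restricted to $B_2$, plus a nonnegative function that is harmonic in $B_2$. Use \eqref{eq:conv} for the first part, and the gradient estimate and Harnack's inequality for the second.

Take $\Phi(s)=\min\{(s-m)_+/a,1\}$ with rational $a>0$. The mean of $w$ on $B_1$ is at most $1/2$, and $w$ differs from its mean by at most $C\mathcal I|\nabla w|$. So for a.e.\ $y$ with $q(y)\ge m+a$,
\[
1-U(y)\le w(y)\le\tfrac12+CU(y)+C\,\mathcal If(y)/a.
\]
If $U(y)\le4\kappa$ and $\kappa$ is small, then $a\lesssim\mathcal If(y)$. The same argument applies to $-q$.
\end{proof}

\section{Gradients carried by sets of small capacity}\label{sec:grad}

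Cutting off a pressure near the obstacles leads to a relation
\begin{equation}\label{eq:rel}
\nabla v=\nu+\dv G,\qquad v,G\in L^2,\quad\nu\in L^1,
\end{equation}
where $\nu$ lives near the obstacles and $G$ is controlled by $\cN(p)$. This section shows that the contribution of $\nu$ to $v$ can be given an arbitrarily small coefficient.

\subsection{Estimates in $L^1$}

\begin{lemma}\label{lem:kill}
For every $\eps>0$ there are $\tau>0$ and $C_\eps$ with the following property. Let \eqref{eq:rel} hold in $B_4$, and let $\nu$ vanish outside a Borel set $A\subset B_4$ whose compact subsets all have $\cp_1<\tau$. Then
\[
\Big|\int\phi\cdot\nu\Big|\le\eps\|\nu\|_{L^1(B_4)}+C_\eps\|G\|_{B_4}\qquad\text{for }\phi\in C^1_c(B_1)^d,\quad|\phi|,|\nabla\phi|\le1.
\]
\end{lemma}
\begin{proof}
For compact $K\subset A$ we construct $z\in H^1_0(B_3)^d$ with
\begin{equation}\label{eq:z}
\dv z=0,\qquad\|z\|_{L^\infty}+\|\nabla z\|\le C_\eps,\qquad|\phi-z|\le\eps\ \text{ a.e. on }K.
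\end{equation}
Testing \eqref{eq:rel} with mollifications of $z$ gives $\int z\cdot\nu=\int G:\nabla z$. The lemma then follows by letting $K$ exhaust $A$ in measure.

Enlarge $K$ to a finite union of closed balls in $B_5$, still of capacity less than $\tau$. Let $\mu$ be its equilibrium measure and $U=C_0\,g*\mu$. Then $U\ge1$ on $K$ and $U$ is harmonic off $K$. Put $t_j=\delta^{k-j}$ for $-1\le j\le k$, with an integer $k$ and $\delta\in(0,1)$ to be chosen. For small $\tau$ we have $\{U>t_{-1}\}\subset B_6$. For $0\le j<k$, the function $\min\{U/t_j,1\}$ is superharmonic and equals $U/t_j$ outside $B_6$. Hence
\[
\min\{U/t_j,1\}=g*\mu_j,
\]
where $\mu_j\ge0$ is carried by $\{U=t_j\}$ and has mass at most $C_0\tau/t_j$.

The Stokeslet $\mathcal S(x)=g(x)I+x\otimes x/|x|^d$ has divergence-free columns. For $|x|\le100$ it satisfies $gI\le\mathcal S\le\Lambda gI$ with $\Lambda=\Lambda(d)$. Define
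\[
\phi_0=\phi,\qquad\phi_{j+1}=\phi_j-\Lambda^{-1}\mathcal S*(\phi_j\mu_j),\qquad a_j=\sup_{\{U\ge t_j\}}|\phi_j|.
\]
Then $|\phi_j|\le2^j$ on $B_{10}$. Let $j<k$ and $U(x)\ge t_j$. The matrix $M=\mathcal S*\mu_j(x)$ satisfies $I\le M\le\Lambda I$, and
\[
\phi_{j+1}(x)=(I-M/\Lambda)\phi_j(x)-\Lambda^{-1}\int\mathcal S(x-y)\big(\phi_j(y)-\phi_j(x)\big)\,d\mu_j(y).
\]
Let $x'$ be a point of $\{U\le t_{j-1}\}$ nearest to $x$, and put $\rho=|x-x'|\in(0,6]$. The measures $\mu_i$ with $i<j$ vanish on $B(x,\rho)$, so $|\nabla\phi_j|\le C_k/\rho$ on $B(x,\rho/2)$. For $\eta<1/2$, the part of the integral over $|y-x|<\eta\rho$ is thus at most $C_k\eta$. On the remaining part $g(x-y)\le C_\eta g(x'-y)$, while $g*\mu_j(x')\le\delta$. Consequently
\[
a_{j+1}\le(1-1/\Lambda)a_j+C_k(\eta+C_\eta\delta).
\]
Choose $k$, then $\eta$, then $\delta$, so that $a_k\le\eps/2$.

The field $z_0=\phi-\phi_k$ is divergence free, and $|z_0|\le C_\eps\min\{U,1\}$ on $B_4$. By \eqref{eq:conv} and $|\nabla\mathcal S(x)|\lesssim|x|^{1-d}$, we also have $\|\nabla z_0\|_{B_4}\le C_\eps$. Take $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Bogovskii's theorem on a ball \cite[Section III.3]{Ga} gives $z_1\in W^{1,2d}_0(B_3)^d$ with $\dv z_1=\nabla\chi\cdot z_0$ and
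\[
\|z_1\|_{L^\infty}\lesssim\|\nabla z_1\|_{L^{2d}}\lesssim\|z_0\|_{L^{2d}(B_3)}\le C_\eps\tau^{1/(2d)}.
\]
The last step uses $\|U\|_{L^1(B_3)}\lesssim\tau$. Put $z=\chi z_0-z_1$. Since $\phi-z=\chi\phi_k+z_1$, \eqref{eq:z} holds for small $\tau$.
\end{proof}

\begin{lemma}\label{lem:weak}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $U\ge0$ be superharmonic in $B_4$. Let \eqref{eq:rel} hold in $B_4$ with $\nu=0$ a.e.\ on $\{U<1\}$, and let $m$ be a median of $v$ on $B_1$. Then
\[
\int_{B_1\cap\{U\le\kappa\}}|v-m|\le\eps\big(\|v\|_{B_4}+\|\nu\|_{L^1(B_4)}\big)+C_\eps\|G\|_{B_4}.
\]
\end{lemma}
\begin{proof}
Otherwise there are $U_n,v_n,\nu_n,G_n,m_n$ with $\|v_n\|_{B_4}+\|\nu_n\|_{L^1(B_4)}=1$ and $G_n\to0$ in $L^2$, for which the left side stays above a positive number. We may replace $U_n$ by $\min\{U_n,1\}$, which is bounded in $H^1(B_3)$.

From $\Delta v_n=\dv\nu_n+\dv\dv G_n$ we see that $v_n$ is a sum of three terms: the convolution of $\nu_n$ with a fixed locally integrable kernel, a singular integral of $G_n$, and a harmonic function bounded in $L^1(B_4)$. So, along a subsequence, $v_n\to v$ and $U_n\to U$ in $L^1(B_3)$ and a.e., where $U$ is superharmonic in $B_4$. We may also assume that $m_n$ tends to a median $m$ of $v$ on $B_1$, and that $|\nabla U_n|^2$ and $|\nu_n|$ converge weakly on $B_3$ to finite measures $\lambda$ and $\varrho$. By dominated convergence, we reach a contradiction once we show
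\begin{equation}\label{eq:const}
v=m\quad\text{a.e. on }B_1\cap\{U\le\kappa\}.
\end{equation}

Fix $\eps'>0$, and let $\tau$ correspond to $\eps'$ in Lemma \ref{lem:kill}. For small $\eta$, let $v^\eta$ be a mollification of $v$ at radius $\eta$, and let $U^\eta(x)$ be the mean of $U$ on $B(x,5\eta)$. With a small constant $c$, put
\[
Z=\{x\in B_1:\lambda(\overline{B(x,5\eta)})\ge c\tau\eta^{d-2}\},\qquad\zeta=\min\{1,\dist(\cdot,Z)/\eta\}.
\]
The set $Z$ is covered by $C\eta^{2-d}/\tau$ balls of radius $15\eta$. Hence $\|1-\zeta\|_{W^{1,1}}\lesssim\eta/\tau$.

Let $x\in B_1\setminus Z$ with $U^\eta(x)<1/4$. For large $n$, the mean $\bar U_n$ of $U_n$ on $B(x,5\eta)$ is at most $1/2$. Use $2(U_n-\bar U_n)$, times a cutoff, as a test function for the capacity. By Poincar\'e's inequality, every compact $K\subset\{U_n=1\}\cap B(x,4\eta)$ satisfies
\[
\cp_\eta(K)\le C\|\nabla U_n\|^2_{B(x,5\eta)}<\tau\eta^{d-2}
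\]
for large $n$. Apply Lemma \ref{lem:kill}, rescaled to $B(x,4\eta)$, to the mollifier times each coordinate vector, and let $n\to\infty$. This gives
\[
|\nabla v^\eta(x)|\lesssim\eps'\eta^{-d}\varrho\big(\overline{B(x,4\eta)}\big).
\]

For Lipschitz $\Phi:\R\to[0,1]$, the function $w_\eta=\zeta\,(1-4U^\eta)_+\Phi(v^\eta)$ therefore satisfies
\[
|\nabla w_\eta|\le4|\nabla U^\eta|+r_\eta\ \text{ on }B_1,\qquad\|r_\eta\|_{L^1(B_1)}\lesssim\eta/\tau+\eps'\Lip(\Phi).
\]
Let $\eta\to0$ and then $\eps'\to0$. We find that $w=(1-4U)_+\Phi(v)$ lies in $W^{1,1}(B_1)$, with $|\nabla w|\le4|\nabla U|$. Lemma \ref{lem:trunc}, applied with $4U$ and $f=0$, gives \eqref{eq:const}.
\end{proof}

\subsection{An estimate in $L^2$}
Let $P_t=\exp(t\Delta)$ be the heat semigroup on $\R^d$, and write $f_t=P_tf$.

\begin{lemma}\label{lem:heat}
Let \eqref{eq:rel} hold in $\R^d$, with $v,\nu,G$ compactly supported. Let $\sigma\ge1$ satisfy $\sigma-1\in L^1$ and $\sup_x\int_0^1\sigma_t(x)\,dt\lesssim1$. Then, for $0<\tau<1$ and $0<t_0\le1/4$,
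\[
\|v\|^2\le C\tau\int\frac{|\nu|^2}\sigma+C_\tau\|G\|^2+C_\tau\int_0^{t_0}\!\!\int\sigma_t\,(P_{2t}|v|)^2\,dx\,dt+C_{t_0}\|v\|_{L^1}^2.
\]
\end{lemma}
\begin{proof}
Put $\beta=\nabla\log\sigma_t$ and $R=\sigma_t\nabla(\nu_t/\sigma_t)$, so that $R_{ij}=\partial_j\nu_{t,i}-\nu_{t,i}\beta_j$. The matrix $\nabla\beta+I/(2t)$ is $(2t)^{-2}$ times the covariance matrix of the probability density proportional to $e^{-|x-y|^2/4t}\sigma(y)$. Hence $-\nabla\beta\le I/(2t)$. Integrating by parts, with summation over $i$ and $j$,
\[
\frac{\|\nu_t\|^2}{2t}\ge-\int\partial_j\beta_i\,\nu_{t,i}\nu_{t,j}=\int\beta_i\nu_{t,j}\,\partial_j\nu_{t,i}+(\beta\cdot\nu_t)\dv\nu_t.
\]
Here $\beta_i\nu_{t,j}=\partial_i\nu_{t,j}-R_{ji}$, and $\int\partial_i\nu_{t,j}\,\partial_j\nu_{t,i}=\|\dv\nu_t\|^2$. It follows that
\begin{equation}\label{eq:key}
2t\|\dv\nu_t\|^2\le\tfrac12\|\nu_t\|^2+Ct\|R\|\,\|\nabla\nu_t\|.
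\end{equation}

Now $\nu_t=\nabla v_t-\dv G_t$, and Plancherel's theorem gives
\[
\int_0^\infty\|\nabla v_t\|^2dt=\tfrac12\|v\|^2,\qquad\int_0^\infty t\|\Delta v_t\|^2dt=\int_0^\infty t\|\nabla^2v_t\|^2dt=\tfrac14\|v\|^2,
\]
and likewise for $G$. Put $X^2=\int_0^{t_0}t\|R\|^2dt$ and $r^2=\int_{t_0}^\infty t\|\Delta v_t\|^2dt\le C_{t_0}\|v\|_{L^1}^2$. Integration of \eqref{eq:key} over $(0,t_0)$ yields
\[
\tfrac12\big(\|v\|-2r-C\|G\|\big)_+^2\le\tfrac14\big(\|v\|+C\|G\|\big)^2+CX\big(\|v\|+\|G\|\big).
\]
Since $\frac14<\frac12$, we obtain $\|v\|\lesssim r+\|G\|+X$.

It remains to bound $X$. We have $(\partial_t-\Delta)(|\nu_t|^2/\sigma_t)=-2|R|^2/\sigma_t$, and $|\nu_t|^2/\sigma_t\le P_t(|\nu|^2/\sigma)$ by the Cauchy--Schwarz inequality. Thus
\[
2\int_0^{t_0}\!\!\int\frac{|R|^2}{\sigma_t}\le\int\frac{|\nu|^2}\sigma.
\]
So the region $\{t\sigma_t\le\tau\}$ contributes at most $\tau\int|\nu|^2/\sigma$ to $X^2$.

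For $t\le t_0$ we have $t^{3/2}|\nabla\sigma_t|\lesssim t\sigma_{2t}\lesssim\int_{2t}^{4t}\sigma_s\,ds\lesssim1$. On $\{t\sigma_t>\tau\}$ this gives $|\beta|\le C_\tau t^{-1/2}$, and so
\[
t|R|^2\le C_\tau\big(t|\nabla\nu_t|^2+|\nu_t|^2\big)\le C_\tau\big(t^{-1}(P_{2t}|v|)^2+t|\nabla^2G_t|^2+|\nabla G_t|^2\big).
\]
On this region $t^{-1}<\sigma_t/\tau$. Integration completes the proof.
\end{proof}

\section{The pressure space on an arbitrary open set}\label{sec:main}

\subsection{The equivalent norm}
Let $H_b=\{q\in L^2(\Omega)\cap H^1_{\rm loc}(\Omega):b^{-1}\nabla q\in L^2(\Omega)^d\}$, and define
\[
\cK(p)^2=\inf_{q\in H_b}\ \|p-q\|^2+\|b^{-1}\nabla q\|^2.
\]

\begin{theorem}\label{thm:main}
For every bounded open set $\Omega\subset\R^d$, $d\ge2$, and every $p\in L^2(\Omega)$,
\[
\cN(p)\approx\cK(p).
\]
The constants depend only on $d$.
\end{theorem}

The proof is given in Section \ref{sec:proof}, after two local estimates.

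\begin{corollary}\label{cor:div}
For $f\in L^2(\Omega)$,
\[
\inf\{\|\nabla u\|^2:\ u\in H^1_0(\Omega)^d,\ \dv u=f\}\approx\|f\|^2+\sup_{q\in H_b}\frac{(f,q)^2}{\|b^{-1}\nabla q\|^2},
\]
where one side is infinite exactly when the other is. In particular, the inf-sup constant of $\Omega$ is comparable to $1/(1+C_P)$, where $C_P\in[0,\infty]$ is the best constant in the scalar inequality $\inf_{c\in\R}\|q-c\|\le C_P\|b^{-1}\nabla q\|$.
\end{corollary}
\begin{proof}
The two sides equal $\sup_p(f,p)^2/\cN(p)^2$ and $\sup_p(f,p)^2/\cK(p)^2$, with $0/0=0$. For the last assertion, take the supremum over $f$ of mean zero and norm one.
\end{proof}

\begin{remark}\rm
If the complement of $\Omega$ has uniformly positive capacity density, then $b$ is comparable to $1/\dist(\cdot,\partial\Omega)$, with constants depending on that density. In a channel this is the Poiseuille scaling. In general the distance is the wrong weight. Consider a large periodic array of balls of radius $a$ and spacing $\ell\gg a$, with $d\ge3$. Midway between the balls, $b^{-2}$ is of order $\ell^d/a^{d-2}\gg\ell^2$, the Darcy scaling found by homogenization \cite{Al}.
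\end{remark}

\subsection{Two local estimates}
Put $\delta_1=\kappa\delta_0$ and $\delta_2=\kappa\delta_1/4$. To each ball $B$ we attach the sets
\[
E_B=B\cap\{U_B\le\delta_2\},\qquad E_B'=8B\cap\{U_B<\delta_1\},\qquad E_B''=8B\cap\{U_B<\delta_0\}.
\]
Then $E_B\subset E_B'\subset E_B''$, and $E_B''\subset\Omega$ up to a null set. Functions on $\Omega$ are extended by zero.

\begin{lemma}\label{lem:poinc}
For every ball $B$ and every $q\in H_b$, it holds that $\inf_{c\in\R}\|q-c\|_{E_B'}\lesssim\|b^{-1}\nabla q\|_{E_B''}$.
\end{lemma}
\begin{proof}
By scaling, let $B=B_1$. Put $\vartheta=(1-U_B/\delta_0)_+$, and take $\chi\in C_c^\infty(B_9)$ with $\chi=1$ on $B_8$. For smooth $\psi$ we have $\chi\vartheta\psi\in H^1_0(\Omega)$. Lemma \ref{lem:hardy}, \eqref{eq:cacc} and density give
\begin{equation}\label{eq:tr}
\|b\vartheta\psi\|_{B_8\cap\Omega}\lesssim\|\psi\|_{H^1(\R^d)},\qquad\psi\in H^1(\R^d).
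\end{equation}

Approximate $\chi\vartheta$ in $H^1$ by $\vartheta_n\in C_c^\infty(\Omega)$. By Lemma \ref{lem:hardy}, $b\vartheta_n\to b\chi\vartheta$ in $L^2$, so $\vartheta_n\nabla q\to\chi\vartheta\nabla q$ in $L^1$. Hence the product rule holds for $\vartheta\Phi(q)$ in $W^{1,1}(B_8)$ whenever $\Phi$ is bounded and Lipschitz. Lemma \ref{lem:trunc}, rescaled to $B_8$ and applied to $U_B/\delta_0$, gives a constant $m$ with
\[
|q(y)-m|\lesssim\int_{B_8}\frac{\vartheta|\nabla q|(x)}{|x-y|^{d-1}}\,dx\qquad\text{for a.e. }y\in E_B'.
\]
Let $0\le f\in L^2(E_B')$ and $\psi=(1-\Delta)^{-1/2}f$, so that $\|\psi\|_{H^1}=\|f\|$. The kernel of $(1-\Delta)^{-1/2}$ is $\gtrsim|x|^{1-d}$ on $B_{16}$. By \eqref{eq:tr},
\[
\int f|q-m|\lesssim\int_{B_8}\psi\vartheta|\nabla q|\lesssim\|f\|\,\|b^{-1}\nabla q\|_{E_B''}.\qedhere
\]
\end{proof}

In the next estimate it is essential that the sets $E_B$ and $E_B'$ do not depend on $\eps$.

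\begin{proposition}\label{prop:local}
For every $\eps>0$ there is $C_\eps$ such that, if $p,G\in L^2$ and $\nabla p=\dv G$ in $\Omega$, then for every ball $B$,
\[
\inf_{c\in\R}\|p-c\|_{E_B}\le C_\eps\|G\|_{E_B'}+\eps\inf_{c\in\R}\|p-c\|_{E_B'}.
\]
\end{proposition}
\begin{proof}
Let $B=B_1$, and drop the index $B$.

\emph{Step 1: cutoffs.} Put
\[
\theta=\min\{1,(2-U/\delta_2)_+\},\qquad\theta'=\min\{1,(2-2U/\delta_1)_+\}.
\]
Their products with functions in $C_c^\infty(B_{10})$ lie in $H^1_0(\Omega)$, and so may be used to test $\nabla p=\dv G$. For a constant $c$, the function $w=\theta'(p-c)$ therefore satisfies
\begin{equation}\label{eq:prod}
\nabla w=\nu'+\dv(\theta'G)\ \text{ in }B_8,\qquad\nu'=\big((p-c)I-G\big)\nabla\theta'.
\end{equation}
Put $Y=(|p-c|+|G|)1_{E'}$. Then $|\nu'|\lesssim Y|\nabla U|$ on $B_8$, and $\nu'=0$ a.e.\ on $\{U<\delta_1/2\}$.

Let $D=B(x,\rho)$ with $4D\subset B_8$, and let $m$ be a median of $w$ on $D$. By \eqref{eq:cacc}, $\|\nabla U\|_{4D}^2\lesssim\rho^{d-2}$, so $\rho^{1-d}\|\nu'\|_{L^1(4D)}\lesssim\rho^{-d/2}\|Y\|_{4D}$. Apply Lemma \ref{lem:weak}, rescaled to $D$, with the potential $2U/\delta_1$. For every $\eta>0$ we obtain
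\begin{equation}\label{eq:med}
\Big(\rho^{-d}\int_{D\cap\{U\le2\delta_2\}}|w-m|\Big)^2\lesssim\rho^{-d}\int_{4D}Z_\eta,\qquad m^2\lesssim\rho^{-d}\int_DY^2,
\end{equation}
where $Z_\eta=\eta^2Y^2+C_\eta|G|^21_{E'}$.

\emph{Step 2: choice of the constant.} Let $c_0$ minimize $\|p-c\|_{E'}$, and put $\mathcal Y=\|p-c_0\|_{E'}+\|G\|_{E'}$. Use \eqref{eq:med} with $c=c_0$ and $D=B_2$, and call the median $m_0$. From now on $c=c_0+m_0$, and $w$, $Y$, $Z_\eta$ refer to this value.

Take $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Put $v=\chi\theta(p-c)$. Since $\theta'=1$ on $\{U\le2\delta_2\}$, we have, for every $\eta>0$,
\begin{equation}\label{eq:L1}
\|Y\|\lesssim\mathcal Y,\qquad\|v\|_{L^1}^2+\int Z_\eta\lesssim\eta^2\mathcal Y^2+C_\eta\|G\|_{E'}^2.
\end{equation}
As in \eqref{eq:prod}, $\nabla v=\nu+\dv(\chi\theta G)$ in $\R^d$, with
\[
|\nu|^2\lesssim Y^2\sigma,\qquad\sigma=1+|\nabla U|^21_{B_8}.
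\]
By \eqref{eq:cacc}, $\int_0^1\sigma_t\,dt\lesssim\Gamma_1*\sigma\lesssim1$. So Lemma \ref{lem:heat} applies to $v$.

\emph{Step 3: the remainder in Lemma \ref{lem:heat}.} Let $M\ge2$, $t_0=(10M)^{-2}$ and $t\le t_0$. Split the integral $P_{2t}|v|(x)$ at $D=B(x,M\sqrt t)$. The outer part is $\lesssim e^{-M^2/16}P_{4t}|v|(x)$. The inner part vanishes unless $x\in B_3$. In that case we use $|v|\le(|m|+|w-m|)1_{\{U\le2\delta_2\}}$ and \eqref{eq:med}. The mean of a nonnegative function over $4D$ is bounded by a constant times its image under $P_{M^2t}$ at $x$. Hence
\[
(P_{2t}|v|)^2\lesssim P_{M^2t}(Y^2)+M^{2d}P_{M^2t}Z_\eta+e^{-M^2/8}P_{4t}(Y^2).
\]
For $f\ge0$ and $a\in\{4,M^2\}$, the semigroup law gives
\[
\int_0^{t_0}\!\!\int\sigma_t\,P_{at}f\,dx\,dt=\int f\int_0^{t_0}\sigma_{(1+a)t}\,dt\,dx\lesssim\frac1a\int f.
\]
Together with Lemma \ref{lem:heat} and \eqref{eq:L1}, this yields
\[
\|v\|^2\le\big(C\tau+C_\tau M^{-2}+C_{\tau,M}\,\eta^2\big)\mathcal Y^2+C_{\tau,M,\eta}\|G\|_{E'}^2.
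\]
Choose $\tau$, then $M$, then $\eta$, so that the bracket is at most $\eps^2$. Since $v=p-c$ on $E$, the proposition follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}
For $q\in H_b$ and $u\in C_c^\infty(\Omega)^d$ we have $(p,\dv u)=(p-q,\dv u)-(\nabla q,u)$. Lemma \ref{lem:hardy} gives $\cN(p)\lesssim\cK(p)$. For the converse we glue the local estimates.

\emph{Step 1: a partition of unity.} For $j\in\mathbb Z$, let $\mathcal B_j$ consist of the balls $B=B(x_B,2^j)$ with $x_B\in2^jd^{-1}\mathbb Z^d$. Let $(\varphi_B)_{B\in\mathcal B_j}$ be a smooth partition of unity subordinate to $\mathcal B_j$, with $|\nabla\varphi_B|\lesssim2^{-j}$. Put
\[
a_j=\sum_{B\in\mathcal B_j}\gamma(x_B,2^{j+1})\varphi_B,\qquad W_j=\sum_{i\le j}a_i,\qquad\omega_B=\gamma(x_B,2^{j+8})\quad(B\in\mathcal B_j).
\]
By \eqref{eq:mono}, $\gamma(y,2^j)\lesssim a_j(y)$ and $a_j(y)+2^j|\nabla a_j(y)|\lesssim\gamma(y,3\cdot2^j)$. Hence, on $\Omega$,
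\begin{equation}\label{eq:Wj}
W(\cdot,2^j)\lesssim W_j,\qquad2^{-j}W_j+|\nabla W_j|\lesssim b.
\end{equation}
On compact subsets of $\Omega$, $W_j$ vanishes for very negative $j$ and tends uniformly to infinity as $j\to\infty$.

By Lemma \ref{lem:wiener}(1), there is $\delta=\delta(d)>0$ such that $y\in B\in\mathcal B_j$ and $W_{j+5}(y)\le\delta$ imply $y\in E_B$. Fix a smooth nonincreasing function $\Theta$, equal to $1$ on $[0,\delta/2]$ and to $0$ on $[\delta,\infty)$. The functions
\[
\chi_B=\varphi_B\big(\Theta(W_{j+5})-\Theta(W_{j+6})\big),\qquad B\in\mathcal B_j,\quad j\in\mathbb Z,
\]
form a smooth, locally finite partition of unity on $\Omega$.

If $\chi_B(y)>0$, then $y\in E_B$. Also $W_{j+6}(y)>\delta/2$, so $2^{-j}\lesssim b(y)$ by \eqref{eq:Wj}. On $B$ we have $a_{j+6}+2^j|\nabla a_{j+6}|\lesssim\omega_B$. Since $W_{j+6}-W_{j+5}=a_{j+6}$, it follows that $\chi_B\lesssim\omega_B$ and $|\nabla\chi_B|\lesssim\omega_B(2^{-j}+|\nabla W_{j+5}|)$. Thus
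\begin{equation}\label{eq:chi}
\chi_B+b^{-1}|\nabla\chi_B|\lesssim\omega_B1_{E_B}.
\end{equation}

\emph{Step 2: weighted overlap.} If $y\in E_B''$ and $B\in\mathcal B_j$, then Lemma \ref{lem:wiener}(2) and \eqref{eq:mono} give
\[
W(y,2^{j+10})\lesssim1,\qquad\omega_B\lesssim W(y,2^{j+10})-W(y,2^{j+9}).
\]
For each $j$ there are boundedly many such $B$. Summing over all balls of all levels,
\begin{equation}\label{eq:overlap}
\sum_B\omega_B1_{E_B''}\lesssim1.
\end{equation}

\emph{Step 3: absorption.} Let $c_B$ minimize $\|p-c\|_{E_B}$, and put $\tilde q=\sum_Bc_B\chi_B$. Then $p-\tilde q=\sum_B(p-c_B)\chi_B$ and $\nabla\tilde q=\sum_B(c_B-p)\nabla\chi_B$. By \eqref{eq:chi}, \eqref{eq:overlap} and the Cauchy--Schwarz inequality,
\[
\cK(p)^2\le\|p-\tilde q\|^2+\|b^{-1}\nabla\tilde q\|^2\lesssim\sum_B\omega_B\|p-c_B\|_{E_B}^2.
\]
Take $G$ from \eqref{eq:G} and any $q\in H_b$. Proposition \ref{prop:local} and Lemma \ref{lem:poinc} give
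\[
\|p-c_B\|_{E_B}^2\le C_\eps\|G\|_{E_B''}^2+C\eps^2\big(\|p-q\|_{E_B''}^2+\|b^{-1}\nabla q\|_{E_B''}^2\big).
\]
Sum with the help of \eqref{eq:overlap}, and take the infimum over $q$:
\[
\cK(p)^2\le C_\eps\cN(p)^2+C\eps^2\cK(p)^2.
\]
Here $C$ does not depend on $\eps$, and $\cK(p)\le\|p\|<\infty$. Choosing $C\eps^2=1/2$ proves the theorem.\qed

\section{Optimal solvers for the finite element problems}\label{sec:sol}

\subsection{An optimal preconditioner}
A grid lists its boundary faces, so it is convenient to use only $\partial\Omega$. Define $\gamma^\partial$ and $b^\partial$ as in \eqref{eq:b}, with $\overline{B(x,s)}\cap\partial\Omega$ in place of $\overline{B(x,s)}\setminus\Omega$.

Since $b^\partial\le b$, Lemma \ref{lem:hardy} holds for $b^\partial$. So does Theorem \ref{thm:main}. To see the lower bound, apply the theorem to the open set $B_R\setminus\partial\Omega$ and the zero extension of $p$. For large $R$, $\Omega$ is a component of this set, so $\cN(p)$ is unchanged. On $\Omega$, the weight of this set is at most $b^\partial+C/R\le2b^\partial$ once $R$ is large enough.

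Let $b_T\approx b^\partial(x_T)$ be given numbers; they are computed in Lemma \ref{lem:tree}. Define a weighted graph Laplacian $L_h$ on $Q_h$ by
\[
(L_hq,q)=\sum_{F=T\cap T'}\frac{|F|}{\diam F}\ \frac{(q_T-q_{T'})^2}{b_T^2+b_{T'}^2},
\]
where $F$ runs over the interior faces.

\begin{theorem}\label{thm:disc}
The operators $S_h^{-1}$ and $I+L_h^{-1}$ are spectrally equivalent on $Q_h$. The constants depend only on $d$ and the shape regularity of $\mathcal T_h$.
\end{theorem}
\begin{proof}
For $p\in Q_h$ we must compare $(S_hp,p)=\sup_{v\in V_h}(p,\dv_hv)^2/\|\nabla_hv\|^2$ with
\[
\cK_h(p)^2:=\big((I+L_h^{-1})^{-1}p,p\big)=\min_{q_h}\ \|p-q_h\|^2+(L_hq_h,q_h).
\]
The minimum may be taken over all piecewise constants. Since $\gamma^\partial(x,s)=0$ for $s<\dist(x,\partial\Omega)$, \eqref{eq:mono} gives
\begin{equation}\label{eq:harn}
b^\partial(x)\le C_a\,b^\partial(y)\qquad\text{if }x,y\in\Omega,\quad|x-y|\le a\dist(x,\partial\Omega).
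\end{equation}
In particular $b_T\lesssim b^\partial$ on $T$, and $b_T\approx b_{T'}$ if $T$ and $T'$ share a face. Also $b_T\lesssim1/h_T$.

\emph{Lower bound.} Interpolation of face means preserves the mean of the gradient on each simplex. Hence $(S_hp,p)\ge\cN(p)^2$.

For an interior face $F=T\cap T'$, let $O_F$ be the image of $T\cup T'$ under the homothety of ratio $1/2$ about the barycenter of $F$. It lies at distance $\gtrsim h_T$ from $\partial\Omega$, so $b^\partial\lesssim b_T$ on $O_F$ by \eqref{eq:harn}. It contains the simplex $T^\circ\subset T$ on which all barycentric coordinates are at least $1/(2d)$. Given $q\in H_{b^\partial}$, let $q_h|_T$ be the mean of $q$ on $T^\circ$. Since $p$ is piecewise constant, $\|p-q_h\|\lesssim\|p-q\|$. Poincar\'e's inequality on the sets $O_F$ gives $(L_hq_h,q_h)\lesssim\|\nabla q/b^\partial\|^2$. By Theorem \ref{thm:main}, $\cK_h(p)\lesssim\cN(p)$.

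\emph{Upper bound.} Given $v\in V_h$, let $\tilde v$ be the continuous piecewise affine field obtained by averaging $v$ at interior vertices and taking zero at boundary vertices. The usual estimate
\[
\|\nabla\tilde v\|^2+\sum_Th_T^{-2}\|v-\tilde v\|_T^2\lesssim\|\nabla_hv\|^2
\]
needs only shape regularity. Indeed, the star of an interior vertex is connected through faces, and each face-connected part of the star of a boundary vertex has a boundary face at that vertex. With Lemma \ref{lem:hardy}, we get $\sum_Tb_T^2\|v\|_T^2\lesssim\|\nabla_hv\|^2$. For piecewise constant $q_h$,
\[
(q_h,\dv_hv)=\sum_{F=T\cap T'}(q_T-q_{T'})\int_Fv\cdot n_T\lesssim(L_hq_h,q_h)^{1/2}\Big(\sum_Tb_T^2\|v\|_T^2\Big)^{1/2}.
\]
Writing $p=(p-q_h)+q_h$ gives $(S_hp,p)\lesssim\cK_h(p)^2$.
\end{proof}

\subsection{Computation of the weights}
Put $J=\log(2+\diam\Omega/\min_Th_T)$. Call a half-open dyadic cube $Q$ of side $\ell_Q$ \emph{terminal} if it meets a boundary face of diameter at least $\ell_Q$. Set $c(Q)=0$ if $Q\cap\partial\Omega=\emptyset$, and $c(Q)=\ell_Q^{d-2}$ if $Q$ is terminal. Otherwise set
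\[
\frac1{c(Q)}=\ell_Q^{2-d}+\Big(\sum_{Q'\text{ child of }Q}c(Q')\Big)^{-1}.
\]

\begin{lemma}\label{lem:tree}
Let $b_T=\sum c(Q)\ell_Q^{1-d}$, summed over the dyadic cubes with $x_T\in3Q$ and $\ell_Q\le4\diam\Omega$. Then $b_T\approx b^\partial(x_T)$, and all $b_T$ can be computed in $\mathcal O(NJ)$ operations.
\end{lemma}
\begin{proof}
Let $Q$ meet $\partial\Omega$, and put $\ell=\ell_Q$. Consider the tree of dyadic cubes $R\subset Q$ that meet $\partial\Omega$, stopped at the first terminal cubes. By the series and parallel laws,
\[
\frac1{c(Q)}=\min_m\sum_R\ell_R^{2-d}m(R)^2,
\]
where $m$ ranges over the probability distributions on the leaves.

For $x,y\in Q$ we have $\sum_{R\ni x,y}\ell_R^{2-d}\lesssim\Gamma_\ell(x-y)$. So a measure $\mu$ on $\partial\Omega\cap Q$ with $\Gamma_\ell*\mu\le1$ has mass $\lesssim c(Q)$. Applying this to restrictions of an equilibrium measure, we get
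\[
\gamma^\partial(x_T,s)\lesssim\ell^{2-d}\sum_{\ell_Q=\ell,\ x_T\in3Q}c(Q)\qquad\text{for }\ell/2\le s<\ell.
\]
Moreover, $\gamma^\partial(x_T,s)$ is nonincreasing for $s\ge\diam\Omega$. Hence $b^\partial(x_T)\lesssim b_T$.

Conversely, take the minimizing $m$. Spread the mass of each leaf $R$ uniformly over $F_R\cap\overline{3R}$, where $F_R$ is a face that makes $R$ terminal. This piece has area $\approx\ell_R^{d-1}$. The mutual $\Gamma_\ell$-energy of two pieces is $\lesssim m(R)m(R')\sum_ss^{2-d}$, summed over those dyadic $s\in[\max\{\ell_R,\ell_{R'}\},\ell]$ for which the ancestors of $R$ and $R'$ of side $s$ coincide or touch. By the Cauchy--Schwarz inequality over touching cubes, the total energy is $\lesssim1/c(Q)$. So $c(Q)\lesssim\cp_\ell(\partial\Omega\cap\overline{3Q})$, and \eqref{eq:mono} gives $b_T\lesssim b^\partial(x_T)$.

Only $\mathcal O(J)$ levels are involved. On each level it suffices to visit the cubes with some $x_T\in3Q$, the cubes that meet a boundary face smaller than themselves, and the children of such cubes. There are $\mathcal O(N)$ of them, and the family is closed under taking parents. By shape regularity, a cube meets boundedly many faces larger than itself. So the lists of incident faces, passed from parents to children, have total length $\mathcal O(N)$ per level.
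\end{proof}

\subsection{Complexity}

\begin{theorem}\label{thm:cost}
Let $\hat A_h$ and $\hat L_h$ be symmetric and spectrally equivalent to $A_h$ and $L_h$. MINRES for \eqref{eq:sys}, with the preconditioner
\[
\begin{pmatrix}\hat A_h^{-1}&0\\0&I+\hat L_h^{-1}\end{pmatrix},
\]
reduces the error in the norm $(\|\nabla_hu\|^2+(S_hp,p))^{1/2}$ by a factor $\eps\le1/2$ in $\mathcal O(\log(1/\eps))$ iterations. A randomized algorithm achieves this reduction, setup included, in an expected number
\[
\mathcal O\big(NJ+N\log^cN\,\log(1/\eps)\big)
\]
of arithmetic operations, where $c$ is an absolute constant. None of the constants depends on the domain or on the grading of the grid.
\end{theorem}
\begin{proof}
The eigenvalues of $\operatorname{diag}(A_h,S_h)^{-1}\mathcal A_h$ lie in $\{1,(1\pm\sqrt5)/2\}$ \cite{MGW}. By Theorem \ref{thm:disc}, the moduli of the eigenvalues of the preconditioned operator are bounded above and below. This gives the iteration count.

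On each simplex, $\|\nabla v\|_T^2\approx h_T^{d-2}\sum_{F,F'\subset T}|v_F-v_{F'}|^2$, where $v_F$ is the mean on $F$. So the matrix of $A_h$ is spectrally equivalent to a symmetric diagonally dominant matrix with $\mathcal O(N)$ nonzero entries, and the matrix of $L_h$ is of this type itself. For such a matrix, Spielman and Teng \cite{ST} construct a symmetric linear operator within a factor $2$ of its pseudoinverse. The expected cost of constructing and of applying it is $\mathcal O(N\log^cN)$, whatever the weights. Lemma \ref{lem:tree} accounts for the rest of the setup.
\end{proof}

\begin{remark}\rm
Let $\Omega$ be a simply connected polygon. The piecewise curl is an isometry from the clamped Morley space onto $\ker D_h$ \cite{FM}. So the clamped plate problem with load $w\mapsto(f,\operatorname{curl}_hw)$ is covered by Theorem \ref{thm:cost}, uniformly in the polygon. Since $\partial\Omega$ is a continuum, one may simply take $b_T=1/\dist(x_T,\partial\Omega)$.
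\end{remark}

\section{Concluding remarks}\label{sec:con}

The results may be summarized as follows.
\begin{itemize}
\item[-] On every bounded open set, the Stokes pressure norm is the norm of a sum of $L^2$ and a weighted $H^1$ space, up to dimensional constants.
\item[-] The weight is explicit, and on a grid it is computed by one recursion over a tree of cubes.
\item[-] The discrete Stokes problem reduces to boundedly many scalar problems per digit, however small the inf-sup constant is.
\end{itemize}
Lemma \ref{lem:weak} is proved by compactness, so the constants are not explicit, and no numerical experiments are reported here. Explicit constants, variable viscosity and slip boundary conditions are left open.

\subsection*{Bibliographic comments}

The aim of reducing fourth-order problems on unstructured grids to Poisson solvers is taken from Zhang and Xu \cite{ZX}. Feng and Zhang \cite{FZ} pursued it through the Stokes complex. The form $I+L^{-1}$ of the preconditioner is due to Cahouet and Chabard \cite{CC}; see \cite{MW} for its interpretation through sums of spaces. Its use against geometric degeneration appears in \cite{MBF,SKKM}. What is new here is the weight $b$ and the validity of the equivalence for all open sets.

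The divergence has a bounded right inverse on John domains \cite{ADM}. Its relation to Poincar\'e inequalities weighted by the distance to the boundary is studied in \cite{DMRT,Du,JKK}. There the passage from solvability to the Poincar\'e inequality uses a Hardy inequality for the distance, which fails on general open sets. Corollary \ref{cor:div} has no such hypothesis.

For uniformly fat complements, Lemma \ref{lem:hardy} is the Hardy inequality of Ancona \cite{An}. Lemma \ref{lem:wiener} is a form of the classical Wiener estimates, and the truncation in Lemma \ref{lem:trunc} goes back to Maz'ya; see \cite{HKM,Ma}.

The bound on $\nabla\beta$ in Lemma \ref{lem:heat} is the Euclidean case of Hamilton's matrix Harnack inequality \cite{Ha}. That lemma is a relative of the Bourgain--Brezis inequality $\|v\|_{L^2}\lesssim\|\nabla v\|_{L^1+H^{-1}}$ for functions of mean zero on the two-dimensional torus \cite{BB}. Heat-flow monotonicity was used for inequalities of this family by Stolyarov \cite{St}. The comparison of Euclidean and tree capacities behind Lemma \ref{lem:tree} is due to Benjamini, Pemantle and Peres; see \cite{PP}.

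\end{document}
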